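\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Sy}{\mathbb{S}^d}
\newcommand{\ep}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Pu}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Stochastic homogenization of degenerate elliptic equations]{A necessary and sufficient condition for stochastic homogenization of fully nonlinear degenerate elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which ellipticity classes of fully nonlinear second-order equations homogenize in every stationary-ergodic medium. Uniform ellipticity may be replaced by two conditions, which together are necessary and sufficient: an interior H\"older estimate, and coercivity along rank-one matrices of one sign. Convexity is neither necessary nor sufficient. In the plane the second condition implies the first, so that a single nondegenerate control suffices. In every dimension the result covers the Caffarelli--Nirenberg--Spruck equations and the truncated Laplacians with stationary data.
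\end{abstract}

\maketitle

\section{Introduction}

In this article we characterize the classes of fully nonlinear elliptic equations for which stationarity and ergodicity of the coefficients imply homogenization. The equations have the form
\begin{equation}\label{e.pde}
F\left(D^2u^\ep,\frac x\ep,\omega\right)=h(x)\quad\mbox{in } U\subseteq\Rd,
\end{equation}
where $F$ is degenerate elliptic. It is not assumed to be uniformly elliptic, convex or concave.

For uniformly elliptic $F$, homogenization was proved by Caffarelli, Souganidis and Wang~\cite{CSW}. Their obstacle method was simplified and extended by Armstrong and Smart~\cite{AS1}. In both papers the Aleksandrov--Bakelman--Pucci (ABP) inequality is applied to a difference of two solutions, which requires ellipticity of the linearized equation. This leaves out control problems and games with degenerate diffusions, as well as most equations defined by the eigenvalues of the Hessian.

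The first-order theory suggests that little can be expected without uniform ellipticity or convexity. Coercive Hamilton--Jacobi equations have uniform Lipschitz estimates. They homogenize when they are convex~\cite{So,RT}, but Ziliotto~\cite{Z} showed that otherwise they need not.

We show that second-order equations behave differently. If $F$ is coercive along rank-one matrices of one sign, then lack of compactness is the only possible obstruction to homogenization (Theorem~\ref{T1}). Conversely, an ellipticity class which lacks either this coercivity or a H\"older estimate contains an equation which does not homogenize (Theorem~\ref{T2}). We then verify the two conditions for several large families of degenerate equations (Theorem~\ref{T3}).

\subsection*{The assumptions}

Let $d\ge2$, and let $(\Omega,\mathcal F,\P)$ be a probability space with a measurable, measure-preserving and ergodic action $(\tau_y)_{y\in\Rd}$. The eigenvalues of a symmetric matrix $M\in\Sy$ are $\mu_1(M)\le\dots\le\mu_d(M)$, and $|M|$ is its operator norm. The letters $e,e'$ always denote unit vectors. Equations are understood in the viscosity sense~\cite{CIL}.

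The operator $F:\Sy\times\Rd\times\Omega\to\R$ is continuous in $(M,y)$ and measurable in $\omega$. We impose the following conditions.

\begin{enumerate}
\item[(F1)] \emph{Stationarity}: $F(M,y,\tau_z\omega)=F(M,y+z,\omega)$.

\smallskip
\item[(F2)] \emph{Degenerate ellipticity}: $F(0,\cdot,\cdot)$ is bounded and, for some $0<\lambda\le1\le\Lambda$ and all $N\ge0$,
\[
\lambda\,\mu_1(N)\le F(M,y,\omega)-F(M+N,y,\omega)\le\Lambda\,\mu_d(N).
\]

\item[(F3)] \emph{Regularity in the microscopic variable}: there is a modulus $\rho$ such that
\[
F(Y,y,\omega)-F(X,x,\omega)\le\rho\big(\beta|x-y|^2+|x-y|\big)
\]
whenever $\beta>0$ and
\[
-3\beta\begin{pmatrix}I&0\\0&I\end{pmatrix}\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3\beta\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.
\]
\end{enumerate}

The lower bound in (F2) is zero whenever $N$ is singular; uniform ellipticity would put $\mu_d(N)$ in place of $\mu_1(N)$. A Bellman--Isaacs operator with bounded costs satisfies (F2) if its diffusion matrices are nonnegative with traces in $[\lambda,\Lambda]$, so they may all have rank one. Condition (F3) is the usual one from~\cite{CIL} and is used only to have a comparison principle. Given (F2), it holds if $F$ is uniformly continuous in $y$, uniformly in $(M,\omega)$.

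The condition which replaces uniform ellipticity is the following.

\begin{enumerate}
\item[(F4)] \emph{Rank-one coercivity}: as $|\xi|\to\infty$, uniformly in $(y,\omega)$,
\[
\mbox{either}\quad F(-\xi\otimes\xi,y,\omega)\to+\infty\qquad\mbox{or}\qquad F(\xi\otimes\xi,y,\omega)\to-\infty .
\]
\end{enumerate}

\subsection*{The main results}

Let $U$ be a smooth, bounded, uniformly convex domain, $g\in C(\partial U)$ and $h\in C(\overline U)$. Under (F2) and (F3), the problem
\begin{equation}\label{e.bvp}
F\left(D^2u^\ep,\frac x\ep,\omega\right)=h\quad\mbox{in } U,\qquad u^\ep=g\quad\mbox{on }\partial U
\end{equation}
has a unique solution (see Section~\ref{s.contact}). We say that $F$ \emph{homogenizes} if there is $\overline F:\Sy\to\R$ satisfying (F2) such that, almost surely and for all such $U,g,h$, the functions $u^\ep$ converge uniformly as $\ep\to0$ to the solution of
\begin{equation}\label{e.eff}
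\overline F(D^2u)=h\quad\mbox{in } U,\qquad u=g\quad\mbox{on }\partial U .
\end{equation}

\begin{thm}\label{T1}
Assume (F1)--(F4). There exist $\overline F:\Sy\to\R$ satisfying (F2) and an event $\Omega_0$ of full probability with the following property. Let $\omega\in\Omega_0$, let $U$ be open and $h\in C(U)$, and suppose that solutions $u_j\in C(U)$ of~\eqref{e.pde}, with $\ep=\ep_j\to0$, converge locally uniformly to $u$. Then $\overline F(D^2u)=h$ in $U$.

In particular, if $\omega\in\Omega_0$ and the solutions of~\eqref{e.bvp} are locally equicontinuous, then they converge uniformly to the solution of~\eqref{e.eff}.
\end{thm}

To describe ellipticity classes, let $G^-\le G^+$ be functions on $\Sy$ which satisfy (F2) and are positively homogeneous of order one. The \emph{class of $(G^-,G^+)$} consists of all random operators $F$, on any probability space, which satisfy (F1)--(F3) and, for some constant $C$,
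\[
G^-(M)-C\le F(M,y,\omega)\le G^+(M)+C .
\]
Uniformly elliptic equations belong to the class of a pair of Pucci operators. At the other extreme, $G^-=G^+=G$ gives the bounded random perturbations of a fixed operator $G$.

\begin{thm}\label{T2}
Every operator in the class of $(G^-,G^+)$ homogenizes if and only if both of the following hold.
\begin{enumerate}
\item[(C)] Either $G^-(-e\otimes e)>0$ for all $e$, or $G^+(e\otimes e)<0$ for all $e$.
\item[(H)] For some $\gamma>0$, the functions $u\in C(B_1)$ satisfying
\[
|u|\le1,\qquad G^-(D^2u)\le1,\qquad G^+(D^2u)\ge-1\quad\mbox{in } B_1
\]
are bounded in $C^{0,\gamma}(B_{1/2})$.
\end{enumerate}
If either condition fails, the class contains an operator for which the solutions of~\eqref{e.bvp} with $U=B_1$ and $g=h=0$ almost surely do not converge uniformly. When $G^-=G^+=G$, this operator has the form $G(M)-f(y,\omega)$, with $f$ bounded and Lipschitz in $y$.
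\end{thm}

Condition (H) concerns only constant-coefficient inequalities. It is often a consequence of an algebraic condition.

\begin{thm}\label{T3}
Conditions (C) and (H) both hold in each of the following cases.
\begin{enumerate}
\item[(i)] $d=2$ and (C) holds.
\item[(ii)] $G^-(I-2e\otimes e)>0$ for all $e$.
\item[(iii)] $G^-=G^+=G$, and $G+c\mu_1$ is nonincreasing on $\Sy$ for some $c>0$. This is so whenever $G$ is a convex symmetric function of the eigenvalues.
\end{enumerate}
In dimension three, neither condition implies the other. With $G^-=G^+=G$, the convex operator
\begin{equation}\label{e.ex1}
G(M)=\max\{-\tr M,\,-M_{11}\}
\end{equation}
satisfies (C) but not (H), and the operator
\begin{equation}\label{e.ex2}
G(M)=(M_{11})_--(M_{22})_+-M_{33}
\end{equation}
satisfies (H) but not (C).
\end{thm}

Thus convexity does not imply homogenization, by~\eqref{e.ex1}. Neither does a H\"older estimate, by~\eqref{e.ex2}, which is a second-order counterpart of Ziliotto's example. The following consequences are verified at the end of Section~\ref{s.holder}. The fields $f$ and $A$ in them are stationary, bounded, and uniformly continuous in $y$ uniformly in $\omega$.

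\begin{enumerate}
\item[(a)] In the plane, every $F$ satisfying (F1)--(F3) and $F(-\xi\otimes\xi,y,\omega)\ge c|\xi|^2-C$, with $c>0$, homogenizes. In particular, a Bellman operator homogenizes as soon as one of its controls is uniformly elliptic.

\item[(b)] Let $\mathcal K\subsetneq\Rd$ be an open, convex, symmetric cone containing the positive orthant. Let $S\in C(\overline{\mathcal K})$ be symmetric, concave, homogeneous of order one, positive in $\mathcal K$ and zero on $\partial\mathcal K$. For $f\ge0$, the Caffarelli--Nirenberg--Spruck equation~\cite{CNS}
\[
S\big(\mu\big(D^2u^\ep+A(x/\ep,\omega)\big)\big)=f(x/\ep,\omega)
\]
homogenizes. This includes the Monge--Amp\`ere, Hessian and Hessian quotient equations, and $f$ may vanish.

\item[(c)] Let $c_1,\dots,c_d\ge0$, not all zero. The equation $-\sum_jc_j\mu_j(D^2u^\ep)=f(x/\ep,\omega)$ homogenizes for every $f$ if and only if $c_1+c_d>0$.
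\end{enumerate}

We do not treat dependence on the gradient or rates of convergence. When (H) fails, our counterexample rules out uniform convergence and says nothing about weaker topologies.

\subsection*{Literature review}

Homogenization of linear nondivergence form equations in random media goes back to Papanicolaou and Varadhan~\cite{PV}. In the uniformly elliptic nonlinear case, an algebraic rate under a finite range of dependence was proved in~\cite{AS3}. For general stationary-ergodic media, the closest earlier result is that of Armstrong and Smart~\cite{AS2}. They allow the lower ellipticity constant to be random, but it must be positive and its reciprocal must have a finite $d$th moment. There are related results for balanced random walks~\cite{GZ}, and for linear equations under independence assumptions~\cite{BD,HM}. Bou-Rabee~\cite{B} proved convergence of the random Abelian sandpile, a particular discrete model which is not uniformly elliptic, by adapting~\cite{AS3} to a setting with one-sided information.

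Degenerate second-order equations are better understood in periodic and almost periodic media; see~\cite{AL,LS,AB}, and~\cite{JLTT} for recent work on the Monge--Amp\`ere equation. In the special case of (b) in which $A=0$ and $S$ is the $k$th root of the $k$th elementary symmetric function, limits can also be identified by the weak continuity of Hessian measures~\cite{TW}.

The use of the density of a contact set to define $\overline F$ comes from~\cite{CSW}, and the use of its equidistribution in a perturbed test function argument from~\cite{CSW,AS1}. Our first counterexample borrows the idea of thin structures on sparse scales from~\cite{Z}. The H\"older estimates use the method of Ishii and Lions~\cite{IL} and, in the plane, a barrier argument in the style of Serrin~\cite{Se}.

\subsection*{Outline of the paper}

Section~\ref{s.ideas} explains the arguments informally. The effective operator is constructed in Section~\ref{s.contact}. Theorem~\ref{T1} and the sufficiency part of Theorem~\ref{T2} are proved in Section~\ref{s.hom}, and Theorem~\ref{T3} in Section~\ref{s.holder}. The last section contains the counterexamples which complete the proof of Theorem~\ref{T2}.

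\section{A brief overview of the main ideas}\label{s.ideas}

Suppose that the first alternative in (F4) holds. Call $z$ a \emph{contact point at level $\alpha$} if there is a nonpositive subsolution of
\[
F(M+D^2w,y,\omega)\le\alpha\quad\mbox{in }\Rd
\]
which vanishes at $z$. We ask for no regularity of $w$, and we even allow it to take the value $-\infty$. The contact points form a stationary set, and we define $\overline F(M)$ as the level at which its density becomes positive.

Both halves of the effective equation follow from this one set. If a limit of solutions is touched from above by a quadratic with Hessian $M$, then the solutions themselves are touched from above by slightly tilted quadratics. By (F4), this happens on a set of measure bounded below. After rescaling, the touching points are approximately contact points, which bounds $\overline F(M)$ from above. If instead the limit is touched from below, we perturb the test function by $\ep^2w(x/\ep)$ as in Evans~\cite{E}. We need this perturbation to be nonpositive on the boundary of a ball and zero at one point near the center, and nothing more. So we never linearize the equation or apply the ABP inequality to a supersolution.

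There are two ways for homogenization to fail. Without (C), there is a hyperplane along which a thin slab can hold a solution up, and another along which a thin slab can hold it down. We let the two kinds of slabs alternate along a sequence of scales. If (C) holds and (H) does not, we show that the constant-coefficient inequalities have solutions with deep \emph{wells} of small volume. Such a well lowers a solution by a fixed amount inside it and has almost no effect elsewhere, so wells can be planted at infinitely many scales. Since subsolutions of a nonconvex equation cannot be added, the main task is to combine the different scales.

\section{The contact set and the identification of $\overline F$}\label{s.contact}

\subsection*{Preliminaries}

By (F2), $F$ is nonincreasing in $M$ and
\begin{equation}\label{e.lip}
|F(M,y,\omega)-F(N,y,\omega)|\le\Lambda|M-N|.
\end{equation}
If $e$ is an eigenvector of $M$ for $\mu_1$, then $M\le-(\mu_1)_-\,e\otimes e+(\mu_d)_+I$. Hence
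\begin{equation}\label{e.rank}
F(M,y,\omega)\ge F\big(-(\mu_1)_-\,e\otimes e,y,\omega\big)-\Lambda(\mu_d)_+ .
\end{equation}

The odd reflection $F^\star(M,y,\omega):=-F(-M,y,\omega)$ preserves (F1)--(F3) and exchanges the two alternatives in (F4). Likewise, replacing $(G^-,G^+)$ by $((G^+)^\star,(G^-)^\star)$ preserves (H) and exchanges the alternatives in (C). Whenever (F4) or (C) is assumed, we may therefore suppose that the first alternative holds.

By (F2), adding $s|x|^2$ with $s>0$ to a subsolution makes it strict. So (F3) yields the comparison principle for~\eqref{e.pde} in bounded open sets, between upper semicontinuous subsolutions and lower semicontinuous supersolutions~\cite[Theorem~3.3 and Section~5.C]{CIL}. The subsolution may take the value $-\infty$, as one sees by taking its maximum with a very negative convex paraboloid.

If $\psi$ is a uniformly convex defining function of $U$ and $g$ is smooth, then $g+s\psi$ and $g-s\psi$ are a subsolution and a supersolution for large $s$, independently of $\ep$ and $\omega$. By Perron's method and approximation of $g$, the problems~\eqref{e.bvp} and~\eqref{e.eff} have unique solutions. These are bounded and attain their boundary values uniformly in $\ep$.

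\subsection*{The contact set}

For $M\in\Sy$, $\alpha\in\R$ and $R\in(0,\infty]$, let $\Cs_R(M,\alpha,\omega)$ be the set of $z\in\Rd$ for which there is an upper semicontinuous $w:B_R(z)\to[-\infty,0]$ such that
\begin{equation}\label{e.w}
w(z)=0\qquad\mbox{and}\qquad F(M+D^2w,y,\omega)\le\alpha\quad\mbox{in } B_R(z).
\end{equation}
The inequality is tested only at points where $w$ is finite. The set $\Cs_R$ decreases in $R$ and increases in $\alpha$. By (F1), $z\in\Cs_R(M,\alpha,\omega)$ if and only if $0\in\Cs_R(M,\alpha,\tau_z\omega)$.

\begin{lem}\label{l.closed}
The set $\{\omega:0\in\Cs_R(M,\alpha,\omega)\}$ is an event. Its probability $m_R(M,\alpha)$ decreases to $m_\infty(M,\alpha)$ as $R\to\infty$.
\end{lem}

\begin{proof}
Suppose that $F_n\to F$ locally uniformly, $R_n\to R$, and $w_n\le0$ satisfies~\eqref{e.w} for $F_n$ in $B_{R_n}$ with $z=0$. The upper relaxed limit of the $w_n$ is nonpositive and vanishes at the origin. It is a subsolution for $F$ in $B_R$, by~\cite[Section~6]{CIL}. Taking $R_n=R$, we see that the condition $0\in\Cs_R$ defines a closed set of operators in $C(\Sy\times\Rd)$, which gives measurability. Taking $F_n=F$ and $R_n=n$, we see that $\Cs_\infty=\bigcap_n\Cs_n$.
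\end{proof}

By the multiparameter ergodic theorem (see~\cite[Chapter~7]{JKO}), there is an event $\Omega_0$ of full probability on which
\begin{equation}\label{e.erg}
\lim_{\ep\to0}\big|V\cap\ep\,\Cs_R(M,\alpha,\omega)\big|=m_R(M,\alpha)\,|V|
\end{equation}
for every ball $V$, all rational $M$ and $\alpha$, and all $R\in\mathbb N\cup\{\infty\}$. This is the event in Theorem~\ref{T1}.

\subsection*{The effective nonlinearity}

\begin{definition}
When the first alternative in (F4) holds, we set
\[
\overline F(M):=\inf\{\alpha\in\R: m_\infty(M,\alpha)>0\}.
\]
\end{definition}

\begin{lem}\label{l.Fbar}
The function $\overline F$ is finite and satisfies (F2). In particular, it is continuous.
\end{lem}

\begin{proof}
If $\alpha\ge\sup F(M,\cdot,\cdot)$, then $w=0$ shows that $\Cs_\infty=\Rd$. If $z\in\Cs_\infty$, then the zero function touches $w$ from above at $z$, so $F(M,z,\omega)\le\alpha$. Thus $\Cs_\infty$ is empty for $\alpha<\inf F(M,\cdot,\cdot)$, and $\overline F(M)$ is finite. For $N\ge0$, (F2) gives
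\begin{align*}
\Cs_\infty(M,\alpha,\omega)&\subseteq\Cs_\infty(M+N,\alpha-\lambda\mu_1(N),\omega),\\
\Cs_\infty(M+N,\alpha,\omega)&\subseteq\Cs_\infty(M,\alpha+\Lambda\mu_d(N),\omega).
\end{align*}
These inclusions give the two inequalities of (F2) for $\overline F$.
\end{proof}

\section{The proof of homogenization}\label{s.hom}

We assume the first alternative in (F4). It is used only in the following form of the ABP inequality.

\begin{lem}\label{l.abp}
For each $M$ and $\alpha$ there is $K>0$ with the following property. Let $B$ be an open ball, let $\ep,\eta>0$, and let $v\in C(\overline B)$ satisfy
\[
F(M+D^2v,x/\ep,\omega)\le\alpha\quad\mbox{in } B.
\]
Let $\Gamma$ be the set of points at which $v-q\cdot x$ attains its maximum over $\overline B$ for some $|q|\le\eta$. If $\Gamma\subseteq B$, then $|\Gamma|\ge K^{-d}|B_\eta|$.
\end{lem}

\begin{proof}
By~\eqref{e.lip}, \eqref{e.rank} and (F4), there is $K$ such that
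\begin{equation}\label{e.K}
X\le0\quad\mbox{and}\quad F(M+X,y,\omega)\le\alpha\qquad\mbox{imply that}\qquad|X|\le K .
\end{equation}
For $\delta>0$, consider the semiconvex function
\[
v^\delta(x):=\max_{z\in\overline B}\Big(v(z)-\frac1{2\delta}|x-z|^2\Big),\qquad x\in\Rd.
\]
If $z$ maximizes $v-q\cdot x$, then $z-\delta q$ maximizes $v^\delta-q\cdot x$ over $\Rd$, and the maximum defining $v^\delta(z-\delta q)$ is attained at $z$. Let $\Gamma^\delta$ be the compact set of all these points $z-\delta q$ with $|q|\le\eta$. As $v^\delta$ is semiconvex and has global supporting planes from above on $\Gamma^\delta$, its gradient exists and is Lipschitz on $\Gamma^\delta$. It maps this set onto $\overline B_\eta$.

At almost every point $z-\delta q$ of $\Gamma^\delta$, the Hessian $X$ of $v^\delta$ exists and is nonpositive, and $(q,X)$ is a superjet of $v$ at $z\in B$. So $|X|\le K$ by~\eqref{e.K}. The area formula gives
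\[
|B_\eta|\le K^d|\Gamma^\delta|\le K^d\big|\Gamma+\overline B_{\delta\eta}\big|.
\]
Since $\Gamma$ is compact, the lemma follows on sending $\delta\to0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{T1}}]
Fix $\omega\in\Omega_0$, and let $u_j$ and $u$ be as in the statement.

\emph{Step 1: $u$ is a subsolution.} Let a smooth function $\varphi$ touch $u$ from above at $x_0$, and suppose that $\overline F(D^2\varphi(x_0))>h(x_0)$. Choose rational $M>D^2\varphi(x_0)$ and $\alpha$ with
\[
h(x_0)<\alpha<\overline F(M).
\]
Let $P$ be the quadratic with Hessian $M$ which agrees with $\varphi$ to first order at $x_0$. There are $c,r>0$ such that $\overline B_r(x_0)\subseteq U$ and
\[
h\le\alpha\quad\mbox{and}\quad u-P\le-c|x-x_0|^2\quad\mbox{in }\overline B_r(x_0).
\]
Apply Lemma~\ref{l.abp} to $v=u_j-P$ in $B_r(x_0)$, with $\eta=cr/4$. For large $j$ the corresponding set $\Gamma_j$ lies in $B_{r/2}(x_0)$, and so $|\Gamma_j|\ge K^{-d}|B_\eta|$.

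Let $x\in\Gamma_j$, with associated slope $q$. The function
\[
w(y):=\ep_j^{-2}\big(v(\ep_jy)-v(x)-q\cdot(\ep_jy-x)\big)
\]
is nonpositive and satisfies~\eqref{e.w} with $z=x/\ep_j$ and $R=r/(2\ep_j)$. Thus, for each fixed $R\in\mathbb N$, we have $\Gamma_j\subseteq\ep_j\Cs_R(M,\alpha,\omega)$ for large $j$. By~\eqref{e.erg},
\[
m_R(M,\alpha)\,|B_r|\ge K^{-d}|B_\eta|.
\]
The right side does not depend on $R$. Lemma~\ref{l.closed} gives $m_\infty(M,\alpha)>0$, which contradicts $\alpha<\overline F(M)$.

\emph{Step 2: $u$ is a supersolution.} Let $\varphi$ touch $u$ from below at $x_0$, and suppose that $\overline F(D^2\varphi(x_0))<h(x_0)$. Choose rational $M<D^2\varphi(x_0)$ and $\alpha$ with
\[
\overline F(M)<\alpha<h(x_0),
\]
and define $P$ as before. There are $c,r>0$ such that
\[
h\ge\alpha\quad\mbox{and}\quad u-P\ge c|x-x_0|^2\quad\mbox{in }\overline B_r(x_0).
\]
Since $m_\infty(M,\alpha)>0$, \eqref{e.erg} provides points $z_j\in\Cs_\infty(M,\alpha,\omega)$ with $x_j:=\ep_jz_j\to x_0$. Let $w_j\le0$ be the corresponding functions in~\eqref{e.w}. Then
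\[
v_j(x):=P(x)+\ep_j^2w_j(x/\ep_j)
\]
is a subsolution of $F(D^2v_j,x/\ep_j,\omega)\le\alpha$, with $v_j\le P$ and $v_j(x_j)=P(x_j)$. By the comparison principle,
\[
(P-u_j)(x_j)=(v_j-u_j)(x_j)\le\max_{\partial B_r(x_0)}(v_j-u_j)\le\max_{\partial B_r(x_0)}(P-u_j).
\]
Sending $j\to\infty$ gives $0\le-cr^2$, a contradiction.

The last assertion of the theorem follows from the Arzel\`a--Ascoli theorem, the uniform boundary estimate and uniqueness for~\eqref{e.eff}.
\end{proof}

\begin{proof}[{\bf Proof of sufficiency in Theorem~\ref{T2}}]
Let $F$ be in the class. By homogeneity and compactness of the unit sphere, (C) implies (F4). The solutions of~\eqref{e.bvp} are uniformly bounded and satisfy $G^-(D^2u^\ep)\le C$ and $G^+(D^2u^\ep)\ge-C$, with $C$ independent of $\ep$. By (H) and scaling they are locally equicontinuous, and Theorem~\ref{T1} applies.
\end{proof}

\section{The H\"older estimate}\label{s.holder}

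\subsection*{Estimates for one-sided inequalities}

Suppose that the first alternative in (C) holds, and put $\kappa:=d^{-1}\min_eG^-(-e\otimes e)>0$. Define the Pucci operators
\[
\Pu^-(M):=\kappa\tr M_--\Lambda\tr M_+,\qquad\Pu^+(M):=-\Pu^-(-M).
\]
By~\eqref{e.rank},
\begin{equation}\label{e.pucci}
G^-\ge\Pu^- .
\end{equation}
We use two classical estimates. Let $R\ge1$ and $t\ge0$, and let $v\in C(B_{2R})$ be nonnegative with $\Pu^+(D^2v)\ge-t$. There are $p,C>0$, depending only on $d,\kappa,\Lambda,R$, such that for all $s>0$,
\begin{align}
\big|\{x\in B_R:v(x)\ge s\}\big|&\le Cs^{-p}\Big(\inf_{B_R}v+t\Big)^p,\label{e.wh}\\
\big|B_R\setminus T_s\big|&\le Cs^{-p}\Big(\sup_{B_{2R}}v+t\Big)^p.\label{e.lin}
\end{align}
Here $T_s$ is the set of points at which a quadratic with Hessian $-sI$ touches $v$ from below. The first estimate is the weak Harnack inequality~\cite[Theorem~4.8]{CC}. The second is the one-sided form of Lin's estimate~\cite{L}; see~\cite[Section~7.1]{CC} or~\cite[Proposition~3.1]{ASS}.

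The next lemma does not use (C).

\begin{lem}\label{l.osc}
If (H) fails, then for every $\sigma\in(0,\frac12)$ there is $w\in C(B_{1/(2\sigma)})$ such that
\begin{equation}\label{e.bad}
\begin{gathered}
-1\le w\le0,\qquad G^-(D^2w)\le\sigma,\qquad G^+(D^2w)\ge-\sigma,\\
w(0)<-1+\sigma,\qquad\sup_{B_{2\sigma}}w>-\sigma .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Suppose that there is no such function for some $\sigma$. Then every $w$ satisfying the first line of~\eqref{e.bad} in $B_{1/\sigma}$ has $\osc_{B_\sigma}w\le1-\sigma$, since otherwise a translate of $w$ would satisfy~\eqref{e.bad}. Let $u$ be as in (H), let $B_r(x)\subseteq B_1$, and put $m:=\max\{\osc_{B_r(x)}u,\sigma r^2\}$. Applying this to $w(y)=m^{-1}\big(u(x+\sigma ry)-\sup_{B_r(x)}u\big)$, we get
\[
\osc_{B_{\sigma^2r}(x)}u\le(1-\sigma)\max\Big\{\osc_{B_r(x)}u,\ \sigma r^2\Big\}.
\]
Iteration gives (H).
\end{proof}

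\subsection*{The proof of Theorem~\ref{T3}}

\begin{proof}[Proof of (i)]
We show that~\eqref{e.bad} is impossible for small $\sigma$. Let $V$ be the component of $\{w<-\frac12\}\cap B_2$ containing the origin. If $\overline V\subseteq B_2$, then $w-\frac1{16}|x|^2$ is at least $-\frac34$ on $\partial V$ and so has a minimum inside $V$. This gives $-\sigma\le G^+(I/8)\le-\lambda/8$, which is false for small $\sigma$.

Hence $V$ contains a path from the origin to the boundary of $(-1,1)^2$. After a rotation, which preserves $\Pu^\pm$, a piece of this path joins the bottom of $[-1,1]\times[0,1]$ to its top within that rectangle. On this arc $v:=-w>\frac12$. By~\eqref{e.pucci}, $\Pu^+(D^2v)\ge-\sigma$.

On the rectangle $T:=[-1,3]\times[0,1]$, set
\[
\ell(x):=x_1+16\big(x_2-\tfrac12\big)^2,\qquad\psi:=\tfrac12\exp(-N)\big(\exp(-N\ell)-\exp(-3N)\big).
\]
Then $\psi<\frac12$ in $T$, and $\psi\le0$ on the top, bottom and right sides. Since $|D\ell|\ge1$, we can fix $N=N(\kappa,\Lambda)$ so large that $\Pu^+(D^2\psi)\le-c_1<0$ in $T$. Let $\sigma<c_1$.

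We claim that $v\ge\psi$ in $(1,3)\times(0,1)$. If not, let $W$ be a component of $\{\psi>v\}$ in the interior of $T$ which meets this set. A path in $\{\psi>v\}$ cannot meet the arc, so it cannot join the left side of $T$ to $\{x_1>1\}$. Therefore $\psi\le v$ on all of $\partial W$. Then $\psi-v$ has a positive maximum inside $W$, where $\Pu^+(D^2\psi)\ge-\sigma$. This is a contradiction.

In particular, $v\ge c_2>0$ in the disc of radius $\frac1{10}$ about $(\frac32,\frac12)$. By~\eqref{e.wh}, $\inf_{B_3}v\ge c_3-\sigma$, with $c_3>0$ independent of $\sigma$. For small $\sigma$ this contradicts the last inequality of~\eqref{e.bad}.
\end{proof}

In the remaining arguments, $u$ is as in (H) and $x_0\in B_{3/4}$. We write $\zeta(x):=128|x-x_0|^2$, so that $\zeta=2$ on $\partial B_{1/8}(x_0)$. All maxima are taken over points of $\overline B_{1/8}(x_0)$.

\begin{proof}[Proof of (ii)]
Condition (C) follows from $-2e\otimes e\le I-2e\otimes e$. By continuity, there are $\gamma\in(0,1)$ and $c>0$ such that $G^-(I-(2-\gamma)e\otimes e)\ge c$ for all $e$. Suppose that
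\[
u(x)-u(x_0)-L|x-x_0|^\gamma-\zeta(x)
\]
has a positive maximum. It is attained at an interior point $x\ne x_0$, and testing there gives $c\gamma L-256\Lambda\le1$. So for large $L$ the maximum is nonpositive. As $x_0$ is arbitrary, (H) follows.
\end{proof}

\begin{proof}[Proof of (iii)]
The hypothesis says that
\begin{equation}\label{e.mu1}
G(X)-G(Y)\ge c\,\big(\mu_1(Y)-\mu_1(X)\big)\quad\mbox{whenever } X\le Y .
\end{equation}
Taking $X=-e\otimes e$ and $Y=0$ gives (C). To prove (H), it suffices to show that
\[
\Phi(x,y):=u(x)-u(y)-L|x-y|^{1/2}-\zeta(x)-\zeta(y)
\]
is nonpositive for large $L$. A positive maximum is attained at interior points $x\ne y$. Let $Z$ be the Hessian of $L|\cdot|^{1/2}$ at $x-y$, so that
\[
Z=a\big(I-\tfrac32e\otimes e\big),\qquad e=\frac{x-y}{|x-y|},\qquad a\ge\frac L2 .
\]
The theorem on sums~\cite[Theorem~3.2]{CIL} and~\eqref{e.lip} give $X,Y\in\Sy$ such that
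\begin{equation}\label{e.sums}
\begin{gathered}
G(X)-G(Y)\le C,\\
X\xi\cdot\xi-Y\eta\cdot\eta\le Z(\xi-\eta)\cdot(\xi-\eta)+|\xi|^2+|\eta|^2\quad\mbox{for all }\xi,\eta\in\Rd,
\end{gathered}
\end{equation}
with $C=C(\Lambda)$. In particular, $X-2I\le Y$.

Let $\eta$ be a unit eigenvector of $Y$ for $\mu_1(Y)$, with $\eta\cdot e\ge0$. Rotating $e$ toward $\eta$ by an angle of at most $\pi/6$, we find a unit vector $\nu$ with $(\nu\cdot e)^2\ge\frac34$ and $\nu\cdot\eta\ge\frac12$. The unit vector $\xi:=\eta-2(\nu\cdot\eta)\nu$ satisfies
\[
Z(\xi-\eta)\cdot(\xi-\eta)=4a(\nu\cdot\eta)^2\big(1-\tfrac32(\nu\cdot e)^2\big)\le-\frac a8 .
\]
Hence $\mu_1(X-2I)\le\mu_1(Y)-a/8$. By~\eqref{e.mu1}, $cL/16\le C+2\Lambda$, which fails for large $L$.

Finally, let $G$ be a convex symmetric function of the eigenvalues. Then $G(M)=\max_{b\in\mathcal A}(-b\cdot\mu(M))$ for a compact, permutation-invariant set $\mathcal A\subseteq\Rd$. By (F2), each $b\in\mathcal A$ has $b_j\ge0$ and $\sum_jb_j\ge\lambda$. By rearrangement, the maximum for $M=Y$ is attained at some $b$ with $b_1\ge\dots\ge b_d$, and then $b_1\ge\lambda/d$. If $X\le Y$, then $\mu_j(X)\le\mu_j(Y)$ for all $j$, and so
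\[
G(X)-G(Y)\ge b\cdot\big(\mu(Y)-\mu(X)\big)\ge\frac\lambda d\big(\mu_1(Y)-\mu_1(X)\big).\qedhere
\]
\end{proof}

\begin{proof}[The two operators in dimension three]
Both are homogeneous and satisfy (F2). For~\eqref{e.ex1} we have $G(-e\otimes e)=1$, which gives (C). Every continuous subharmonic function of $x'=(x_2,x_3)$ solves $G(D^2u)=0$. The functions $\max\{s\log|x'|,-1\}$, with $s\downarrow0$, show that (H) fails.

For~\eqref{e.ex2} we have $G(-e_2\otimes e_2)=G(e_1\otimes e_1)=0$, so (C) fails. To prove (H), write $G(M)=\sum_jg_j(M_{jj})$. Each $g_j$ is nonincreasing and $1$-Lipschitz, and $g_j(-s)-g_j(s)\ge s$ for $s\ge0$. Fix $i$, and let
\[
\Phi(x,y):=u(x)-u(y)-L|x_i-y_i|^{1/2}-\beta\sum_{j\ne i}(x_j-y_j)^2-\zeta(x)-\zeta(y).
\]
Suppose that $\Phi>0$ at a pair of points differing only in the $i$th coordinate. Then $\max\Phi$ is bounded below by a positive number independent of $\beta$. Since $u$ is continuous, the maximum point has $x_i\ne y_i$ for large $\beta$. We obtain~\eqref{e.sums} with a matrix $Z$ such that $Z_{ii}\le-L/4$. Therefore
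\[
X_{jj}\le Y_{jj}+2\ \mbox{ for all } j,\qquad X_{ii}\le1-L/4,\qquad Y_{ii}\ge L/4-1.
\]
For $L\ge4$ this gives $G(X)-G(Y)\ge L/4-5$, which is impossible for large $L$. Thus $u$ satisfies a H\"older estimate in each coordinate direction.
\end{proof}

\subsection*{The examples}

In (a), \eqref{e.rank} gives $F\ge G^--C$ for a minimal Pucci operator $G^-$. Since $M\ge\mu_1(M)I$, (F2) gives $F\le G^++C$ with $G^+:=\Lambda(\mu_1)_--\lambda(\mu_1)_+$. Theorem~\ref{T3}(i) applies.

In (b), following Harvey and Lawson~\cite{HL}, we interpret the equation as $F=0$ with
\[
F(M,y,\omega):=\inf\big\{t:\ \mu(M+A(y,\omega)+tI)\in\overline{\mathcal K}\ \mbox{ and }\ S\big(\mu(M+A(y,\omega)+tI)\big)\ge f(y,\omega)\big\}.
\]
Let $G$ be the same expression with $A=0$ and $f=0$. It is a convex, symmetric, homogeneous function of the eigenvalues. As $S$ is superadditive, it is nondecreasing, and $F$ and $G$ satisfy (F2) with $\lambda=\Lambda=1$. For the same reason, changing $(A,f)$ to $(A',f')$ changes $F$ by at most $|A-A'|+|f-f'|/S(1,\dots,1)$. So (F3) holds and $F-G$ is bounded. Theorem~\ref{T3}(iii) applies.

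In (c), the operator $G=-\sum_jc_j\mu_j$ has $G(-e\otimes e)=c_1$ and $G(e\otimes e)=-c_d$. If $c_1=c_d=0$, then (C) fails. Otherwise Theorem~\ref{T3}(iii) applies to $G$ or to $G^\star$.

\section{The counterexamples}

It remains to prove the necessity of (C) and (H). For $a\in\{0,1\}$ and $s\in[0,1]$, set
\begin{equation}\label{e.two}
F_s(M):=\cos^2\Big(\frac{\pi s}2\Big)\big(G^-(M)-a\big)+\sin^2\Big(\frac{\pi s}2\Big)\big(G^+(M)+1\big).
\end{equation}
This is nondecreasing in $s$. Our examples are $F(M,y,\omega):=F_{\chi(y,\omega)}(M)$, where $\chi$ is stationary, $1$-Lipschitz in $y$ and takes values in $[0,1]$.

Such an $F$ satisfies (F1) and (F2), and lies between $G^--1$ and $G^++1$. It also satisfies (F3). Indeed, for a bounded Lipschitz function $\theta$, the matrix inequality in (F3) gives
\[
\theta(x)^2X\le\theta(y)^2Y+3\beta\big(\theta(x)-\theta(y)\big)^2I,
\]
and $\theta^2G^\pm(M)=G^\pm(\theta^2M)$. So $F$ is in the class. If $G^-=G^+=G$, it has the form $G(M)-f(y,\omega)$. From now on, $u^\ep$ is the solution of~\eqref{e.bvp} with $U=B_1$ and $g=h=0$.

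\subsection*{The random medium}

We use the cutting and stacking construction from ergodic theory. Let $L_0=1$, and let $L_n/L_{n-1}$ be positive integers tending to infinity. Write $Q_n:=[0,L_n]^d$, and let $c_n$ be its center. An \emph{$n$-cell} is a translate of $Q_n$ by an element of $L_n\Zd$.

\begin{lem}\label{l.stack}
Let $\chi_n:\Rd\to[0,1]$ be $1$-Lipschitz and $L_n\Zd$-periodic. Suppose that $\chi_n=\chi_{n-1}$ on all but a proportion at most $2^{-n}$ of the $(n-1)$-cells in $Q_n$. Then there is a stationary-ergodic, $1$-Lipschitz field $\chi$ with values in $[0,1]$ and the following property. For each ball $D\subseteq[0,1]^d$ and infinite set $J\subseteq\mathbb N$, almost surely, there are infinitely many $n\in J$ for which some $z_n\in L_nD$ satisfies
\begin{equation}\label{e.see}
\chi(y,\omega)=\chi_n(z_n+y)\quad\mbox{whenever } z_n+y\in Q_n .
\end{equation}
\end{lem}

\begin{proof}
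Let $\Omega$ be the compact group of sequences $\omega=(z_n)_{n\ge0}$ with $z_n\in\Rd/L_n\Zd$ and $z_n\equiv z_{n-1}$ modulo $L_{n-1}\Zd$. Let $\P$ be Haar measure, and let $\tau_y$ add $y$ to each coordinate. This action is translation by a dense subgroup, so it is ergodic. The field
\[
\chi(y,\omega):=\limsup_{n\to\infty}\chi_n(z_n+y)
\]
is stationary and $1$-Lipschitz.

Represent $z_n$ in $[0,L_n)^d$, and write $z_n=z_{n-1}+L_{n-1}k_n$. The vectors $k_n$ are independent, and the $(n-1)$-cell $L_{n-1}k_n+Q_{n-1}$, which contains $z_n$, is uniformly distributed among those in $Q_n$. By the first Borel--Cantelli lemma, almost surely $\chi_n=\chi_{n-1}$ on this cell for all large $n$. It follows that~\eqref{e.see} holds for all large $n$. The events that this cell lies in $L_nD$ are independent, and their probabilities tend to $|D|$. The second Borel--Cantelli lemma completes the proof.
\end{proof}

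\subsection*{The necessity of (C)}

Suppose that $G^-(-e\otimes e)\le0$ and $G^+(e'\otimes e')\ge0$ for some $e$ and $e'$. Take $a=1$ in~\eqref{e.two}. Let $\nu_n:=e$ for even $n$ and $\nu_n:=e'$ for odd $n$, and define the slabs
\[
H_n:=\big\{y\in\overline B_{L_n/4}(c_n):|(y-c_n)\cdot\nu_n|\le1\big\}.
\]
Starting from $\chi_0=0$, define $\chi_n$ on $Q_n$ by
\[
\chi_n:=\begin{cases}\min\{\chi_{n-1},\ \dist(\cdot,H_n)\},&n\mbox{ even},\\[2pt]\max\{\chi_{n-1},\ 1-\dist(\cdot,H_n)\},&n\mbox{ odd},\end{cases}
\]
and extend it periodically. The change is confined to the unit neighborhood of $H_n$, which meets a proportion $O(L_{n-1}/L_n)$ of the $(n-1)$-cells. So Lemma~\ref{l.stack} applies if $L_n/L_{n-1}$ grows fast enough.

Fix a rational $s\in(0,\frac12)$, and put $\ep_n:=8/L_n$. Almost surely there are infinitely many even $n$ for which~\eqref{e.see} holds with $x_n:=\ep_n(c_n-z_n)\in B_s$. For these $n$, the equation for $u^{\ep_n}$ reads $G^-(D^2u^{\ep_n})=1$ in the slab $\{x\in B_1:|(x-x_n)\cdot e|\le\ep_n\}$. Let $\theta:=1/(2\Lambda)$, choose $A>(\theta+\lambda^{-1})\ep_n^{-2}$, and set
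\[
\underline u(x):=\max\Big\{\theta(1-|x|^2)-A\big((x-x_n)\cdot e\big)^2,\ \lambda^{-1}(|x|^2-1)\Big\}.
\]
The second function is a subsolution in $B_1$, because $G^+(2I/\lambda)+1\le-1$. By the choice of $A$, the first function attains the maximum only inside the slab. There it is a subsolution, because
\[
G^-(-2\theta I-2Ae\otimes e)\le2AG^-(-e\otimes e)+2\theta\Lambda\le1 .
\]
As $\underline u\le0$ on $\partial B_1$, comparison gives $u^{\ep_n}(x_n)\ge\frac34\theta$.

The reflected argument gives, for infinitely many odd $n$, a point $x_n\in B_s$ with $u^{\ep_n}(x_n)\le-\frac34\theta$. A uniform limit of $u^\ep$ would therefore oscillate by at least $\frac32\theta$ in every $B_s$. Hence, almost surely, there is no such limit.

\subsection*{The necessity of (H)}

We may now assume that the first alternative in (C) holds and that (H) fails. Take $a=0$ in~\eqref{e.two}, so that $F_0=G^-$ and $F_1=G^++1$. The next lemma constructs a single well. Property (ii) is what will allow us to combine different scales.

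\begin{lem}\label{l.well}
For each $\eta>0$ there is $R\ge3$ with the following property. For every $\delta\in(0,\eta/\Lambda]$, there exist a Lipschitz function $\phi:\Rd\to[0,1]$, a function $v\in C(\Rd)$ vanishing outside $B_R$, and a compact set $E\subseteq\overline B_R$ with $|E|\le\delta$, such that:
\begin{enumerate}
\item[(i)] $F_{\phi(x)}(D^2v)\le\eta$ in $\Rd$;
\item[(ii)] in $\Rd\setminus E$, we have $\phi=0$, and $v$ is smooth with $|D^2v|\le\delta$;
\item[(iii)] every nonpositive $u\in C(\overline B_1)$ with $F_{\phi(x)}(D^2u)\le0$ in $B_1$ satisfies $u(0)\le-1/(8\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $R\ge3$ large, depending only on $\eta$, $\lambda$ and $\Lambda$, there is a smooth radial function $b$ which is negative in $B_R$, vanishes outside $B_R$, and satisfies
\[
D^2b\ge\lambda^{-1}I\quad\mbox{in } B_2,\qquad D^2b\ge-(\eta/\Lambda)I\quad\mbox{in }\Rd.
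\]
To obtain it, let the radial derivative be $r/\lambda$ for $r\le2$ and then return slowly to zero. We have $F_1(D^2b)\le0$ in $B_2$ and $F_0(D^2b)\le\eta$ everywhere. Put $A:=4\max|b|$.

Let $w$ be given by Lemma~\ref{l.osc}, with $\sigma$ to be taken small depending on $\eta$ and $\delta$. Choose $\phi$ equal to $1$ on $\{x\in\overline B_1:w\le-\frac34\}$, with compact support in $\{x\in B_2:w<-\frac12\}$.

\emph{Step 1: proof of (iii).} Let $\theta:=1/(4\Lambda)$ and $V:=\{x\in B_1:w<-\frac34\}$. This set contains the origin, and $\phi=1$ on it. The function $\overline u:=w+1+\theta(|x|^2-1)$ is nonnegative on $\partial V$, and
\[
F_1(D^2\overline u)\ge-\sigma-2\Lambda\theta+1>0\quad\mbox{in } V.
\]
By comparison, $u(0)\le\overline u(0)\le\sigma-\theta\le-1/(8\Lambda)$ for small $\sigma$.

\emph{Step 2: a subsolution with compact support.} By sup-convolution, there is a semiconvex function $w^\sharp$ on $B_{2R}$ with
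\[
w\le w^\sharp\le\min\{w+\tfrac14,0\}\qquad\mbox{and}\qquad G^-(D^2w^\sharp)\le\sigma.
\]
Set $\tilde v:=\max\{Aw^\sharp,b\}$. This function vanishes in $B_{2R}\setminus B_R$, and we extend it by zero. On $\supp\phi$ we have $w^\sharp<-\frac14$, so $\tilde v=b$ near $\supp\phi$ and $F_\phi(D^2\tilde v)\le F_1(D^2b)\le0$ on $\supp\phi$. Elsewhere the operator is $F_0=G^-$, and $G^-(D^2\tilde v)\le\max\{A\sigma,\eta\}$. Thus $\tilde v$ satisfies (i) if $A\sigma\le\eta$.

\emph{Step 3: the Hessian is small at most points.} By~\eqref{e.pucci} and~\eqref{e.bad}, the function $-w^\sharp$ is nonnegative, satisfies $\Pu^+(D^2(-w^\sharp))\ge-\sigma$, and has infimum at most $\sigma$ in $B_R$. Apply~\eqref{e.wh} to it with $s=\sigma^{1/2}$, and apply~\eqref{e.lin} to $\min\{-w^\sharp,\sigma^{1/2}\}$ with $s=\sigma^{1/4}$. Outside a subset of $B_R$ whose measure tends to zero with $\sigma$, we find that $w^\sharp$ is twice differentiable and
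\[
w^\sharp>-\sigma^{1/2},\qquad D^2w^\sharp\le\sigma^{1/4}I.
\]
At these points, $\Pu^-(D^2w^\sharp)\le\sigma$ improves the last bound to $|D^2w^\sharp|\le C\sigma^{1/4}$.

Let $Z$ be the set of points of $B_R$ at which $Aw^\sharp>b$, the function $w^\sharp$ is twice differentiable, and $|D^2\tilde v|\le\delta/2$. It is disjoint from $\supp\phi$. Since $b<0$ in $B_R$, we can fix $\sigma$ so small that $|B_R\setminus Z|\le\delta/2$.

\emph{Step 4: smoothing on most of the ball.} Let $s\in(0,1)$. For $x\in Z$, let $P_x$ be the second-order Taylor polynomial of $\tilde v$ at $x$, and put
\[
P_{x,r}(y):=P_x(y)+\frac\delta4\big((1-s)r^2-|y-x|^2\big).
\]
For all sufficiently small $r$, we have $\overline B_r(x)\subseteq B_R\setminus\supp\phi$ and
\[
P_{x,r}<\tilde v\quad\mbox{on }\partial B_r(x),\qquad P_{x,r}>\tilde v\quad\mbox{in } B_{(1-s)r}(x).
\]
Moreover $|D^2P_{x,r}|\le\delta$, so that $G^-(D^2P_{x,r})\le\Lambda\delta\le\eta$.

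By Vitali's covering theorem, finitely many disjoint balls $\overline B_{r_i}(x_i)$ of this kind cover $Z$ up to a set of measure $s$. Let $v:=\max\{\tilde v,P_{x_i,r_i}\}$ in the $i$th ball and $v:=\tilde v$ elsewhere. Then (i) still holds, and (ii) holds with
\[
E:=\overline B_R\setminus\bigcup_iB_{(1-s)r_i}(x_i).
\]
Finally, $|E|\le\delta/2+s+ds|B_R|\le\delta$ for small $s$.
\end{proof}

We now plant wells at a sequence of scales. Fix $\eta:=\lambda/(64\Lambda)$ and the corresponding $R$. We construct $L_n$ and continuous, $L_n\Zd$-periodic functions $\chi_n$ and $v_n$ which vanish near the boundaries of the $n$-cells and satisfy
\begin{equation}\label{e.ind}
F_{\chi_n(y)}(D^2v_n)\le(2-2^{-n})\eta\quad\mbox{in }\Rd .
\end{equation}
We begin with $\chi_0=v_0=0$.

At step $n$, take $(\phi,v,E)$ from Lemma~\ref{l.well} with $\delta=2^{-n}\eta/\Lambda$. For a large multiple $L_n$ of $L_{n-1}$, put $\ell_n:=L_n/(8R)$. Let $K$ be the union of the $(n-1)$-cells in $Q_n$ which do not meet $c_n+\ell_nE$. On $Q_n$, define
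\begin{align*}
\chi_n(y)&:=\phi\Big(\frac{y-c_n}{\ell_n}\Big)+\mathbf 1_K(y)\,\chi_{n-1}(y),\\
v_n(y)&:=\ell_n^2\,v\Big(\frac{y-c_n}{\ell_n}\Big)+\mathbf 1_K(y)\,v_{n-1}(y),
\end{align*}
and extend periodically. Since $E$ is compact and $|E|\le\delta$, for large $L_n$ the set $K$ omits a proportion at most $2^{-n}$ of the cells. We also take $L_n\ge nL_{n-1}$ so large that $\phi(\cdot/\ell_n)$ is $1$-Lipschitz and
\begin{equation}\label{e.small}
\max|v_{n-1}|\le\ell_n^2/n .
\end{equation}
The two terms of $\chi_n$ are $1$-Lipschitz and are never both nonzero. So $\chi_n$ is $1$-Lipschitz with values in $[0,1]$, and it equals $\chi_{n-1}$ on $K$.

We check~\eqref{e.ind}. Inside a cell of $K$, the function $v_n$ is the sum of $v_{n-1}$ and a smooth function with Hessian at most $\delta$ in norm. By~\eqref{e.lip}, the bound increases there by at most $\Lambda\delta=2^{-n}\eta$. Near any other point, the second terms of $\chi_n$ and $v_n$ vanish, and Lemma~\ref{l.well}(i) applies. This completes the induction.

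Let $\chi$ be given by Lemma~\ref{l.stack}, and put $\ep_n:=1/(2\ell_n)$. Since $F_s(0)\ge0$, we have $u^\ep\le0$. Almost surely, each of the following two situations occurs for infinitely many $n$.

\emph{The domain contains a well:} \eqref{e.see} holds with $|z_n-c_n|<\ell_n$. Since $\chi_n\ge\phi((\cdot-c_n)/\ell_n)$ and $F_s$ is nondecreasing in $s$, Lemma~\ref{l.well}(iii) applies to the function $x\mapsto4u^{\ep_n}\big(\ep_n(c_n-z_n)+x/2\big)$. Hence
\begin{equation}\label{e.low}
\min_{\overline B_1}u^{\ep_n}\le-\frac1{32\Lambda}.
\end{equation}

\emph{The domain is far from the well:} \eqref{e.see} holds with $|z_n-c_n-\frac52R\ell_ne_1|<\ell_n$. Then $\overline B_{2\ell_n}(z_n)$ lies in $Q_n\setminus B_{R\ell_n}(c_n)$, where $|v_n|\le\ell_n^2/n$ by~\eqref{e.small}. By~\eqref{e.ind} and (F2), the function
\[
x\mapsto\ep_n^2\,v_n\Big(z_n+\frac x{\ep_n}\Big)-\frac1{4n}+\frac\eta\lambda\big(|x|^2-1\big)
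\]
is a subsolution in $B_1$, and it is nonpositive on $\partial B_1$. Hence
\begin{equation}\label{e.high}
\min_{\overline B_1}u^{\ep_n}\ge-\frac1{2n}-\frac1{64\Lambda}.
\end{equation}

By~\eqref{e.low} and~\eqref{e.high}, the minimum of $u^\ep$ almost surely has no limit as $\ep\to0$. So $u^\ep$ does not converge uniformly, and the proof of Theorem~\ref{T2} is complete. \qed

\end{document}
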